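\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,booktabs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SP}{\mathrm{Sp}}
\newcommand{\Un}{\mathrm{U}}
\newcommand{\G}{\mathrm{G}_2}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\un}{\mathfrak{u}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\hook}{\mathbin{\lrcorner}}
\newcommand{\te}{\tilde e}
\newcommand{\tE}{\tilde E}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}
\title{Complete cohomogeneity-one metrics with holonomy $\G$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Complete manifolds with holonomy $\G$ and a cohomogeneity-one action of a
compact Lie group are classified, with no assumption on the group, the
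topology or the asymptotic geometry. Up to scale and finite covers they are
the Bryant--Salamon metrics, the known families with
$\SU(2)^2\times\Un(1)$-symmetry, and one further family with symmetry
$\SU(2)^2$. The last is the $\mathbb A_7$ family predicted in the physics
literature, of which only one end had been constructed. The whole family is
obtained here. It is parametrised by an open interval and its members are
asymptotically locally conical of dihedral type.
\end{abstract}
\maketitle

\section{Introduction}

A Riemannian seven-manifold has holonomy contained in $\G$ when its metric
is induced by a positive three-form $\phi$ that is closed and coclosed. Such
metrics are Ricci-flat, so the homogeneous ones are flat. The largest
symmetry compatible with full holonomy is therefore an action of
cohomogeneity one, meaning that the generic orbit is a hypersurface.

The first complete examples, due to Bryant \& Salamon~\cite{BS}, are of this
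kind. Cleyton \& Swann~\cite{CS} listed the compact groups that can act and
classified the solutions when the group is simple: the only complete metrics
with full holonomy are then those of Bryant \& Salamon on $\Lambda^2_-S^4$
and $\Lambda^2_-\C P^2$. Many more examples have symmetry
$\SU(2)^2\times\Un(1)$. One was found by Brandhuber et al.~\cite{BGGG} and
was extended to a family by Bogoyavlenskaya~\cite{Bog}. Foscolo, Haskins \&
Nordstr\"om~\cite{FHN1} constructed infinitely many further families and
classified the complete simply-connected manifolds with this symmetry.

Without the extra circle much less was known. Numerical work of Cveti\v c et
al.~\cite{CGLP} on a six-function ansatz indicated that the circle is forced
when the singular orbit is $S^3$. On the other hand, Hori et al.~\cite{HHPRW}
predicted a family $\mathbb A_7$ with symmetry only $\SU(2)^2$, analogous to
the Atiyah--Hitchin metric. Foscolo, Haskins \& Nordstr\"om~\cite{FHN2}
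recently constructed the members near one end of this family by
desingularising a conically singular space. They ask, after their
Example~11.12, for a construction of the whole family by ODE methods. They
also show that a complete $\G$-manifold has a circle symmetry if it is
asymptotically locally conical (ALC) of cyclic type.

In this paper we classify the complete cohomogeneity-one manifolds with
holonomy $\G$ for all compact groups. The result is Theorem~\ref{thm:main}
and the list is Table~\ref{tab:all}. We first show that if the group is not
simple then $\SU(2)^2$ acts with cohomogeneity one. We then prove that
completeness forces an extra circle symmetry, except on one manifold
$M_{1,1}$, an $\R^2$-bundle over $S^2\times S^3$. There the remaining local
solutions depend on parameters $\alpha\in(0,1)$ and $\beta>0$, and we prove
that for each $\alpha$ exactly one $\beta$ gives a complete metric. These
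metrics are pairwise non-homothetic and ALC of dihedral type. They make up
the whole $\mathbb A_7$ family.

We use the Hamiltonian form of the equations from
\cite{Hitchin,Brandhuber,MS,FHN1}. Invariant regions and shooting arguments
were used in~\cite{FHN1} for the equations with circle symmetry. The main new
ingredients are an obstruction to completeness for the full system,
Proposition~\ref{prop:obstruction}, and a positivity property of its
linearisation, Proposition~\ref{prop:monotone}. The classifications of
\cite{CS} and~\cite{FHN1} are quoted, not reproved. We do not study the
degenerations as $\alpha\to0$ or~$1$, nor weak holonomy $\G$ with non-simple
symmetry, for which see~\cite{SS}.

\section{$\G$-Structures}\label{sec:G2}

Let $M$ be a complete connected manifold with holonomy equal to $\G$, and let
$G$ be a compact connected Lie group acting isometrically and almost
effectively with cohomogeneity one. The metric is real analytic, and no cover
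of $M$ has a non-zero parallel vector field. Since $\phi$ spans the parallel
three-forms, it is $G$-invariant.

Killing fields on a compact Ricci-flat manifold are parallel, so $M$ is not
compact. By the Cheeger--Gromoll theorem, neither $M$ nor a double cover has
two ends. Hence $M/G=[0,\infty)$ and $M$ retracts onto a singular orbit
$G/H$. If $K\subset H$ is the principal isotropy group, then $H/K$ is a
sphere of positive dimension.

Let $\gamma(t)$ be a unit-speed geodesic leaving $G/H$ orthogonally. Pulling
back by $(t,h)\mapsto h\gamma(t)$ we write
\[
 g=dt^2+g_t,\qquad \phi=dt\wedge\omega+\psi,
\]
where $g_t$, $\omega$ and $\psi$ are left-invariant tensors on $G$, smooth in
$t\geqslant0$. At $t=0$ the kernel of $g_t$ is $\mathfrak h$, and
\begin{equation}\label{eq:bc}
 V\hook\omega=0,\quad V\hook\psi=0\qquad\text{for }V\in\mathfrak h .
\end{equation}
For $t>0$ the pair $(\omega,\psi)$ is an $\SU(3)$-structure on the orbit,
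with $d\psi=0$, $d\omega^2=0$ and $\dot\psi=d\omega$. If $J$ is its almost
complex structure, then $(X\hook\psi)\wedge\psi$ is a fixed non-zero multiple
of $JX\hook\omega^3$. Moreover, $X\hook Y\hook\psi=0$ only if $X$ and $Y$ are
linearly dependent over~$\C$.

For any Ricci-flat metric $dt^2+g_t$ of this type, complete or not, the
logarithmic derivative $h$ of the orbit volume satisfies
$\dot h\leqslant-h^2/6$. Thus the volume is bounded on any finite interval
$[t_0,t_1)$ of existence, and it is non-decreasing if the metric exists for
all large~$t$.

Suppose $X$ is central in $\mathfrak g$ and that $X^\flat$ restricts to a
closed form on each principal orbit. Then
$dX^\flat=dt\wedge\partial_tX^\flat$ is decomposable. As $X$ preserves
$\phi$, this two-form lies in $\mathfrak g_2$, which has no non-zero
decomposable elements. So $X$ is parallel, and therefore zero.

\begin{proposition}\label{prop:central}
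There is no non-zero central $X\in\mathfrak g$ for which $X^\flat$ is closed
on every principal orbit.\qed
\end{proposition}

\section{Principal Orbits}\label{sec:orbits}

By \cite[\S3]{CS}, either $\mathfrak g$ is one of the simple algebras
$\mathfrak g_2$, $\mathfrak{sp}(2)$, $\su(3)$, or $(\mathfrak g,\mathfrak k)$
is one of
\begin{gather*}
 (3\su(2),\su(2)),\quad(2\su(2)+\un(1),\un(1)),\quad(2\su(2),0),\\
 (\su(3)+\un(1),\su(2)),\quad(\su(2)+3\un(1),0),\quad(6\un(1),0).
\end{gather*}
In the first row a subgroup covered by $\SU(2)^2$ is transitive on the
orbits, unless $\mathfrak g=2\su(2)+\un(1)$ and $\mathfrak k\subset2\su(2)$.
In that case the orbit is covered by $T^{1,1}\times S^1$, where
$T^{1,1}=\SU(2)^2/\Delta\Un(1)$. We exclude this orbit and the second row by
Proposition~\ref{prop:central}. For $6\un(1)$ this is immediate.

Consider the orbits $S^5\times S^1$ and $T^{1,1}\times S^1$. Write
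$\mathfrak g=\mathfrak k+\langle Y,X\rangle+\mathfrak m$, where $X$ is
central, $Y\in[\mathfrak g,\mathfrak g]$ commutes with $\mathfrak k$, and
$\mathfrak m$ is a four-dimensional $\mathfrak k$-module with no trivial
summand. Let $\eta,\theta$ be dual to $Y,X$, so $d\theta=0$. The plane
$\langle Y,X\rangle$ is a complex line orthogonal to $\mathfrak m$. Hence
\[
 \psi=\eta\wedge\sigma_1+\theta\wedge\sigma_2,\qquad
 \sigma_i\in\Lambda^2\mathfrak m^*,
\]
and $(\sigma_i\wedge\sigma_j)$ is proportional to the Gram matrix of $(Y,X)$.

The invariant two-forms on $\mathfrak m$ are spanned by $\omega_1=d\eta$,
$\omega_2$, $\omega_3$ and, for $T^{1,1}$ only, a closed form $\omega_0$.
These are orthogonal for the wedge product, with
$\omega_1^2=\omega_2^2=\omega_3^2=-\omega_0^2$, and
$d\omega_2=c\,\eta\wedge\omega_3$, $d\omega_3=-c\,\eta\wedge\omega_2$ for
some $c\ne0$. Thus $d\psi=0$ gives
\[
 \sigma_1=\sigma+p\,\omega_0,\qquad\sigma_2=b\,\omega_1+q\,\omega_0,\qquad
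 \sigma\in\langle\omega_2,\omega_3\rangle,
\]
with $p=q=0$ for $S^5$. As $\dot\psi=d\omega$, both $p$ and $q$ are constant.
Definiteness of the Gram matrix gives $|\sigma|\geqslant|p|$ and
$|b|\geqslant|q|$.

Apply \eqref{eq:bc} to some $V\in\mathfrak h\setminus\mathfrak k$. If $V$ has
a non-zero component in $\mathfrak m$, that component annihilates $\sigma_1$
and $\sigma_2$ at $t=0$, and so $pq\,\omega_0^2=\sigma_1\wedge\sigma_2=0$.
Otherwise $\eta(V)\sigma_1+\theta(V)\sigma_2=0$, so $\sigma$ or $b$ vanishes
at $t=0$, and again $pq=0$. Therefore $X\perp Y$ for all $t$ and
$X^\flat=|X|^2\theta$, contrary to Proposition~\ref{prop:central}.

Now let $\mathfrak g=\su(2)+\mathfrak z$ with $\mathfrak z=3\un(1)$, and take
bases $e_i$ of $\su(2)^*$ and $\theta_a$ of $\mathfrak z^*$. Closedness gives
\[
 \psi=p\,e_{123}+q\,\theta_{123}+\sum A_{ia}\,de_i\wedge\theta_a,
\]
with $p$ and $q$ constant. If $q=0$, any two vectors of $\mathfrak z$ would
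be dependent over $\C$, which is impossible. So \eqref{eq:bc} implies first
that $\mathfrak h\subset\su(2)$ and then that $p=0$. For $X\in\mathfrak z$
the form $(X\hook\psi)\wedge\psi$ is now divisible by $\theta_{123}$, whence
$J\mathfrak z=\su(2)$.

Choose a basis $X_a$ of $\mathfrak z$ with $X_3$ in the kernel of
$\omega|_{\mathfrak z}$. The invariant one-form
$X_1\hook X_2\hook X_3\hook\omega^2$ is closed and vanishes on $\mathfrak z$,
so it is zero. It equals $\pm2\omega(X_1,X_2)\,X_3\hook\omega$, so
$\omega|_{\mathfrak z}=0$. Hence $\mathfrak z$ is orthogonal to
$J\mathfrak z=\su(2)$. Each $X_a^\flat$ is then a combination of the closed
forms $\theta_b$, again a contradiction.

In the surviving cases a compact semisimple group is transitive on $G/H$, so
$\pi_1(M)=\pi_1(G/H)$ is finite.

\begin{theorem}\label{thm:orbits}
Let $M$ be a complete manifold with holonomy $\G$, of cohomogeneity one under
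a compact connected Lie group $G$. Then $\pi_1(M)$ is finite. Either $G$ is
simple, or $\SU(2)^2$ acts on $M$ with the same orbits as~$G$.\qed
\end{theorem}

\section{Finite Isotropy: The Equations}

From now on $G=\SU(2)^2$. Let $E_i$ and $\tE_i$ be bases of the two factors,
with dual forms satisfying $de_i=-e_j\wedge e_k$ and
$d\te_i=-\te_j\wedge\te_k$ for $(ijk)$ cyclic. We use the following normal
form, see \cite[\S\S3--4]{MS} and~\cite{FHN1}. For a suitable choice of such
bases, an invariant torsion-free $\G$-structure on $I\times G$ is
\begin{equation}\label{eq:phi}
 \phi=p\,e_{123}+q\,\te_{123}+d\Bigl(\sum a_i(t)\,e_i\wedge\te_i\Bigr),
\end{equation}
with $p,q$ constant. Put $x_k=\dot a_i\dot a_j$ and
\[
 F=2\sum_{i<j}a_i^2a_j^2-\sum a_i^4-4(p-q)a_1a_2a_3-2pq\sum a_i^2-p^2q^2 .
\]
Changing the bases and the sign of $\phi$, we may assume that all
$\dot a_i>0$, and we are free to permute the indices. The equations are
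\begin{equation}\label{eq:ode}
 \dot x_k=\frac{\partial\sqrt F}{\partial a_k},\qquad
 2\dot a_1\dot a_2\dot a_3=\sqrt F .
\end{equation}
The planes $\mathfrak m_k=\langle E_k,\tE_k\rangle$ are mutually orthogonal
and
\begin{multline}\label{eq:metric}
 x_k\,|yE_k+z\tE_k|^2=(a_ia_j-pa_k)y^2\\
 +(a_k^2-a_i^2-a_j^2-pq)yz+(a_ia_j+qa_k)z^2 .
\end{multline}
The determinant of $g_t$ on $\mathfrak m_k$ is $\dot a_k^2$, so the orbit
volume is proportional to $\sqrt F$.

Fix $k$ and write $v=a_i+a_j$, $w=a_i-a_j$. By \eqref{eq:metric} the
functions
\begin{align*}
 N_k&=x_k|E_k-\tE_k|^2=v^2-(a_k+p)(a_k-q),\\
 R_k&=x_k|E_k+\tE_k|^2=(a_k-p)(a_k+q)-w^2
\end{align*}
are positive, and one checks that
\begin{equation}\label{eq:F}
 F=N_kR_k-(p+q)^2a_k^2 .
\end{equation}
Since $x_j+x_i=\dot a_k\dot v$ and $x_j-x_i=\dot a_k\dot w$,
equations~\eqref{eq:ode} give
\begin{equation}\label{eq:vw}
 (\dot a_k\dot v)^{\displaystyle\cdot}=\frac{2R_k}{\sqrt F}\,v,\qquad
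 (\dot a_k\dot w)^{\displaystyle\cdot}=\frac{2N_k}{\sqrt F}\,w .
\end{equation}
We may use $v$ as a parameter. The slope $\zeta=dw/dv$ lies in $(-1,1)$, and
$2\sqrt F=\dot a_k\dot v^2(1-\zeta^2)$. Hence \eqref{eq:vw} yields
\begin{equation}\label{eq:zeta}
 \frac{d\zeta}{dv}=(1-\zeta^2)\,\frac{N_kR_k}{F}
 \Bigl(\frac w{R_k}-\frac{\zeta v}{N_k}\Bigr).
\end{equation}

\section{Monotonicity and Completeness}

Put $\Phi_k=\dot a_kw\dot w$. By \eqref{eq:vw},
\[
 \dot\Phi_k=\dot a_k\dot w^2+2N_kw^2/\sqrt F .
\]
The equation for $w$ is linear, so either $w\equiv0$, or $w$ and $\dot w$
have no common zero and $\Phi_k$ is strictly increasing. In the second case
$w$ has at most one zero.

Suppose that the solution exists for all large $t$. Then $F$ is
non-decreasing, so $\dot a_1\dot a_2\dot a_3$ is bounded away from zero and
$a_1+a_2+a_3\to\infty$. Assume that
\begin{equation}\label{eq:small}
 a_k\leqslant\bigl(\tfrac12+o(1)\bigr)(a_i+a_j)\qquad\text{as }t\to\infty .
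\end{equation}
This holds for at least one $k$, because one of the three functions is
eventually the smallest. Then $v\to\infty$ and, as $a_k$ is increasing,
$|a_k|\leqslant(\frac12+o(1))v$. Using $R_k>0$ we get
\[
 v^2/R_k\geqslant4-o(1),\qquad v^2/N_k\leqslant\tfrac43+o(1),\qquad
 |w|\leqslant\bigl(\tfrac12+o(1)\bigr)v .
\]

Suppose that $\Phi_k>0$ at some time. Exchanging $i$ and $j$ if necessary, we
have $w>0$ and $\zeta>0$ from then on. By \eqref{eq:zeta}, the function
$\rho=v\zeta/w$ satisfies
\[
 v\frac{d\rho}{dv}=\rho-\rho^2+(1-\zeta^2)\,\frac{N_kR_k}F
 \Bigl(\frac{v^2}{R_k}-\rho\frac{v^2}{N_k}\Bigr).
\]
Let $v$ be large and $\rho\leqslant5/4$. Then
$\zeta\leqslant\frac58+o(1)$, so $1-\zeta^2>3/5$. The last bracket exceeds
$9/4$, and $N_kR_k/F\geqslant1$ by~\eqref{eq:F}. Thus
\[
 v\frac{d\rho}{dv}>-\frac5{16}+\frac{27}{20}>1 .
\]
It follows that $\rho>5/4$ for all large $v$. But then $w$ grows at least
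like $v^{5/4}$, which contradicts $w=O(v)$.

\begin{proposition}\label{prop:obstruction}
Consider an invariant torsion-free $\G$-structure \eqref{eq:phi} that exists
for all large $t$. Some index $k$ satisfies \eqref{eq:small}, and for every
such index $\Phi_k\leqslant0$ on the whole interval of existence.\qed
\end{proposition}

\section{Singular Orbits and Boundary Conditions}\label{sec:bc}

Let $M$ be complete and simply connected, with holonomy $\G$. If
$a_i\equiv a_j$, the left-invariant vector field $E_k+\tE_k$ preserves
$\phi$. It defines a local Killing field commuting with $\mathfrak g$, which
extends to all of $M$ by~\cite{Nomizu}. So in this case $M$ has
$\SU(2)^2\times\Un(1)$-symmetry.

As $K$ is finite and $H/K$ is a sphere, $\mathfrak h$ is $\su(2)$ or
$\un(1)$. The planes $\mathfrak m_k$ remain orthogonal at $t=0$, so
$\mathfrak h=\ker g_0$ is the sum of its intersections with them.

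Suppose that $\mathfrak h=\su(2)$. Each $\mathfrak m_k$ is abelian, so it
meets $\mathfrak h$ in a line and $\dot a_k(0)=0$. Hence $\Phi_k(0)=0$ for
all $k$, and $\Phi_k>0$ for $t>0$ unless $a_i\equiv a_j$. By
Proposition~\ref{prop:obstruction}, two of the $a_i$ coincide.

Now let $\mathfrak h$ be spanned by $V=yE_3+z\tE_3$, and put $v=a_1+a_2$,
$w=a_1-a_2$. The metric is non-degenerate on $\mathfrak m_1$ and
$\mathfrak m_2$ at $t=0$. The Jacobi field induced by $V$ has a simple zero
there, with derivative normal to $G/H$. Therefore
$\dot a_1(0),\dot a_2(0)>0$ and
\[
 \dot a_3=ct+O(t^2),\qquad\sqrt F=2c\,x_3(0)\,t+O(t^2),\qquad c>0 .
\]
The condition $V\hook\psi=0$ at $t=0$ reads
\begin{equation}\label{eq:init}
 py=a_3z,\qquad a_3y=-qz,\qquad(y-z)v=0,\qquad(y+z)w=0 .
\end{equation}
The left-hand side of the first equation in \eqref{eq:vw} tends to
$c\,\dot v(0)>0$. If $y=z$, then $R_3=O(t^2)$ and the right-hand side tends
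to zero. So $y\ne z$ and $v(0)=0$, and the same equation gives
$R_3(0)=c^2x_3(0)>0$.

Suppose that $y\ne-z$. Then $w(0)=0$ and
$(p,a_3(0),q)=\lambda(z^2,yz,-y^2)$ for some $\lambda$, so
\[
 R_3(0)=-\lambda^2yz(y-z)^2,\qquad N_3(0)=-\lambda^2yz(y+z)^2 .
\]
Hence $yz<0$ and $\nu:=N_3(0)/R_3(0)$ lies in $(0,1)$. The second equation in
\eqref{eq:vw} is $(\dot a_3\dot w)^{\displaystyle\cdot}=(c\nu+O(t))\,w/t$.
Integrating it shows that $C(t)=\sup_{[0,t]}|\dot w|$ satisfies
$C(t)\leqslant(\nu+O(t))\,C(t)$. Thus $w\equiv0$.

There remains the case $y=-z$, where $a_3(0)=-p=q$. Put
\[
 u_0=a_1+a_2+a_3-q,\qquad u_k=a_i+a_j-a_k+q .
\]
Then $N_k=u_0u_k$, $R_k=u_iu_j$ and $F=u_0u_1u_2u_3$. Since $u_0$ increases
from zero, all four functions are positive for $t>0$. At $t=0$ the product of
$u_1=2q-w$ and $u_2=2q+w$ is positive, so $2q>|w(0)|$. Also $N_3=O(t^2)$, so
\eqref{eq:vw} gives $\dot w(0)=0$. After rescaling, and exchanging $a_1$ with
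$a_2$ if necessary, we have $-p=q=1$ and
\begin{equation}\label{eq:data}
 a(0)=(\alpha,-\alpha,1),\qquad\dot a(0)=(\beta,\beta,0),\qquad
 0\leqslant\alpha<1,\quad\beta>0 .
\end{equation}

Write $f=\log F$, with partial derivatives $f_i$ and $f_{ij}$, and put
$\kappa=\frac14x_3^{-3/2}$. With $v$ as parameter, \eqref{eq:ode} is
equivalent to
\begin{equation}\label{eq:vsys}
\begin{aligned}
 w_v&=\zeta,&
 \zeta_v&=(1-\zeta^2)\Bigl(\frac w{R_3}-\frac{\zeta v}{N_3}\Bigr),\\
 (a_3)_v&=\kappa\sqrt{F(1-\zeta^2)},&
 \kappa_v&=-\tfrac32\kappa f_3\,(a_3)_v .
\end{aligned}
\end{equation}
In \S\ref{sec:smooth} we show that there is exactly one smooth solution with
the data~\eqref{eq:data}. It is analytic in $v$, $\alpha$ and
$\kappa(0)=1/(4\beta^3)$, the value $\kappa(0)=0$ being allowed
in~\eqref{eq:vsys}, and
\begin{equation}\label{eq:taylor}
 w=2\alpha+O(v^2),\qquad
 a_3=1+\frac{\sqrt{1-\alpha^2}}{4\beta^3}\,v^2+O(v^4).
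\end{equation}
We also show there that it defines a smooth $\G$-structure near the zero
section of
\[
 M_{1,1}=G\times_H\C,\qquad H=\{\exp\theta(E_3-\tE_3)\},
\]
where $H$ acts on $\C$ by $e^{2i\theta}$, with kernel $\mathbb Z_4$. If
$\alpha=0$, uniqueness gives $a_1\equiv a_2$.

\begin{proposition}\label{prop:bc}
Let $M$ be complete and simply connected, with holonomy $\G$ and a
cohomogeneity-one action of $\SU(2)^2$. Either two of the $a_i$ coincide and
$M$ has $\SU(2)^2\times\Un(1)$-symmetry, or, up to scale, $\phi$ is the
solution with data \eqref{eq:data} for some $\alpha\in(0,1)$ and
$\beta>0$.\qed
\end{proposition}

\section{Solutions: Existence}\label{sec:exist}

Fix $\alpha\in(0,1)$. Since $\Phi_3(0)=0$, we have $\Phi_3>0$ for $t>0$, and
so
\begin{equation}\label{eq:12}
 a_1>a_2,\qquad x_1<x_2 .
\end{equation}
For small $t>0$ we also have
\begin{equation}\label{eq:bal}
 a_3>a_1,\qquad\dot a_3<\dot a_1\quad(\text{that is, }x_1<x_3).
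\end{equation}
Call the solution \emph{balanced} if \eqref{eq:bal} holds on its maximal
interval. Say that it is of \emph{type I} if $a_1>a_3$ somewhere, and of
\emph{type II} if $\dot a_3>\dot a_1$ somewhere. As $\Phi_2$ is strictly
increasing, exactly one of these three possibilities occurs. Types I and II
are open conditions on $(\alpha,\beta)$.

A complete solution is balanced. Indeed, the function that is eventually
smallest is not $a_1$, by~\eqref{eq:12}, and it is not $a_3$, by
Proposition~\ref{prop:obstruction}. So it is $a_2$, and the same proposition
gives $\Phi_2\leqslant0$.

For the converse, let a prime denote differentiation with respect to $\tau$,
where $d\tau=\frac12\sqrt F\,dt$. Equations~\eqref{eq:ode} become
\begin{equation}\label{eq:tau}
 a_k'=\frac1{x_k},\qquad
 x_k'=f_k=\frac1{u_0}+\frac1{u_i}+\frac1{u_j}-\frac1{u_k}.
\end{equation}
While \eqref{eq:bal} holds, $u_3$ is increasing and
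\begin{equation}\label{eq:order}
 u_3<u_1<u_2,\qquad u_3<u_0 .
\end{equation}
Thus, away from $t=0$, the $f_k$ are bounded. Also $f_1>0$, so $x_1$ is
increasing, and it is the smallest of the $x_k$. A balanced solution
therefore exists for all large $\tau$. As $\sqrt F$ is bounded on finite
$t$-intervals, $t\to\infty$ and the metric on $M_{1,1}$ is complete. Note
that $x_2=O(\tau)$, so $a_2\to\infty$.

We next show that large $\beta$ gives type I. Consider \eqref{eq:vsys} with
$\kappa\equiv0$, so that $a_3\equiv1$, $N_3=v^2$ and $R_3=4-w^2$. Here
$\zeta>0$ and $w>0$ for $v>0$. Fix a small $v_0>0$. For $v\geqslant v_0$, as
long as $a_1=(v+w)/2\leqslant1+v_0/4$, we have $w\leqslant2-v_0/2$, the
parameter $v$ is bounded, and $\artanh\zeta$ has bounded derivative. So the
solution continues until $a_1>1=a_3$. By continuity in $\kappa(0)$, the same
happens for all large~$\beta$.

Small $\beta$ gives type II. Suppose that a solution is not of type II, so
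$(a_3)_v\leqslant(1+\zeta)/2<1$ throughout. In this paragraph constants
depend only on $\alpha$. For $v\leqslant(1-\alpha)/2$ we have
$a_1\leqslant\alpha+v<1$, so the solution exists on this range, whether it is
balanced or of type I. There $w\leqslant(1+3\alpha)/2<2$, so $R_3$ is bounded
away from zero and $\zeta_v\leqslant C$. Hence $\zeta\leqslant1/2$ on an
interval $[0,v_0]$ independent of~$\beta$. On this interval
$a_3-1\leqslant3v/4$, so $N_3\geqslant7v^2/16$. Moreover
$f_3\leqslant2(a_3+1)/R_3\leqslant C$, so $\kappa\geqslant c\beta^{-3}$. Now
\eqref{eq:vsys} gives $1>(a_3)_v\geqslant c'v_0\beta^{-3}$ at $v=v_0$, which
bounds $\beta$ from below.

The interval $(0,\infty)$ is not the union of two disjoint non-empty open
sets, and we conclude:

\begin{proposition}\label{prop:exist}
Let $0<\alpha<1$. The solution with data \eqref{eq:data} is complete if and
only if it is balanced. It is of type I for large $\beta$, of type II for
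small $\beta$, and balanced for at least one~$\beta$.\qed
\end{proposition}

\section{Solutions: Uniqueness}\label{sec:unique}

In this section and the next we single out the index $2$, and put
\begin{gather*}
 s=a_2,\qquad v=a_1+a_3,\qquad w=a_3-a_1,\qquad
 \mu=-\frac{dw}{dv}=\frac{x_3-x_1}{x_3+x_1},\\
 N=u_0u_2=v^2-(s-1)^2,\qquad R=u_1u_3=(s+1)^2-w^2 .
\end{gather*}
Condition \eqref{eq:bal} says that $w>0$ and $\mu>0$. While it holds, $w<1$
and $v>2s$. The slopes $\lambda_i=da_i/ds=x_2/x_i$, for $i=1,3$, satisfy
\begin{equation}\label{eq:ssys}
 \frac{d\lambda_i}{ds}=\lambda_i(f_2-\lambda_if_i).
\end{equation}

We need two facts about balanced solutions. The first is that
\begin{equation}\label{eq:wzero}
 w\to0\qquad\text{as }s\to\infty .
\end{equation}
By \eqref{eq:order}, $d\log x_2/ds=f_2>1/u_3>1/(s+1)$, so
$x_2\geqslant c(s+1)$ for $s\geqslant1$. Hence
\[
 \frac d{ds}(x_3-x_1)=-\frac{4x_2w}R\leqslant-\frac{4cw}{s+1}.
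\]
As $x_3-x_1$ stays positive and $w$ is decreasing, \eqref{eq:wzero} follows.

The second fact is that
\begin{equation}\label{eq:barrier}
 \frac\mu w<\frac2{s+1}\qquad\text{whenever }s\geqslant1 .
\end{equation}
For $s\geqslant1$ we have $R\geqslant\frac34(s+1)^2$ and, as $v>2s$,
\[
 \frac vN\leqslant\frac{2s}{(3s-1)(s+1)}\leqslant\frac1{s+1}.
\]
By \eqref{eq:zeta}, the ratio $r=\mu/w$ satisfies
$dr/dv\geqslant r^2-1/R-rv/N$. If $r\geqslant2/(s+1)$, this is at least
$r^2(1-\frac13-\frac12)=r^2/6$. The inequality $r\geqslant2/(s+1)$ then
persists, and $r$ blows up at a finite value of $v$. This is impossible for a
balanced solution.

Now put $U_k=u_k^{-2}$ and $U=U_0+U_1+U_2+U_3$, so that
\[
 f_{kk}=-U,\qquad f_{ij}=U_i+U_j-U_k-U_0,\qquad|f_{ij}|\leqslant U .
\]
Define $c_{ij}=f_{ij}/(x_ix_j)$ for $i\ne j$. Then
\begin{align*}
 x_1x_2x_3(c_{13}-c_{23})&=(x_1+x_2)(U_1-U_2)+(x_2-x_1)(U_3-U_0),\\
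 x_1x_2x_3(c_{23}-c_{12})&=(x_1+x_3)(U_3-U_1)-(x_3-x_1)(U_2-U_0)\\
 &=4(x_1+x_3)\Bigl(\frac{w(s+1)}{R^2}-\frac{\mu v(s-1)}{N^2}\Bigr).
\end{align*}
At a point where \eqref{eq:bal} holds, the first expression is positive by
\eqref{eq:12} and~\eqref{eq:order}. So is the second if $s\leqslant1$. It is
also positive if $s>1$ and \eqref{eq:barrier} holds at that point, because
\[
 \frac{2v(s-1)}{N^2}\leqslant\frac{4s(s-1)}{(3s-1)^2(s+1)^2}
 <\frac1{(s+1)^2}\leqslant\frac{(s+1)^2}{R^2}.
\]
Thus \eqref{eq:bal} and \eqref{eq:barrier} at a point imply
\begin{equation}\label{eq:c}
 c_{13}>c_{23}>c_{12}.
\end{equation}

We now vary $\beta$, keeping $\alpha$ fixed. Let
$\xi_i=x_i\,\partial_\beta a_i$, the derivative being taken at fixed $\tau$.
Linearising \eqref{eq:tau} gives $\partial_\beta x_i=x_i'\xi_i-x_i\xi_i'$.
Together with $x_i''=\sum_jf_{ij}/x_j$ this leads to
\[
 \xi_i''=\sum_{j\ne i}c_{ij}(\xi_i-\xi_j),\qquad
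 \frac{x_i''}{x_i}=\sum_{j\ne i}c_{ij}-\frac U{x_i^2}.
\]
Put $X=\xi_1-\xi_2$ and $Y=\xi_2-\xi_3$. The derivatives at fixed $s$ are
\begin{equation}\label{eq:XY}
 \partial_\beta a_1|_s=X/x_1,\qquad\partial_\beta a_3|_s=-Y/x_3 ,
\end{equation}
and
\begin{align*}
 X''&=(2c_{12}+c_{13})X+(c_{13}-c_{23})Y,\\
 Y''&=(c_{13}-c_{12})X+(2c_{23}+c_{13})Y .
\end{align*}
The Wronskians $W_1=x_1^2(X/x_1)'$, $W_2=x_2^2(Y/x_2)'$ and
$W_3=x_3^2(Y/x_3)'$ therefore satisfy
\begin{equation}\label{eq:W}
\begin{aligned}
 W_1'/x_1&=(c_{12}+U/x_1^2)X+(c_{13}-c_{23})Y,\\
 W_2'/x_2&=(c_{13}-c_{12})(X+Y)+(c_{23}+U/x_2^2)Y,\\
 W_3'/x_3&=(c_{13}-c_{12})X+(c_{23}+U/x_3^2)Y .
\end{aligned}
\end{equation}
Assume \eqref{eq:bal} and \eqref{eq:c} on an interval $-\alpha<s<S$. Since
$|c_{ij}|\leqslant U/(x_ix_j)$ and $x_1<x_2$, the coefficients in the first
line are non-negative. So are those in the second line when
$x_2\leqslant x_3$, and those in the third when $x_3\leqslant x_2$.

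To find the initial signs, put $\sigma=s+\alpha$. The $x_i$ are analytic in
$\sigma$. At $\sigma=0$, both $x_1$ and $x_2$ have simple zeros,
$x_2-x_1=O(\sigma^2)$ and $x_3=\beta^2$. By \eqref{eq:taylor},
$a_3=1+\sqrt{1-\alpha^2}\,\beta^{-3}\sigma^2+O(\sigma^3)$. So $Y$ is a
positive multiple of $\sigma^2$ to leading order, and $Y,W_2>0$ for small
$\sigma>0$. The function $A=X/x_1$ is analytic and vanishes at $\sigma=0$.
The first line of \eqref{eq:W} reads
\[
 \frac d{d\sigma}\Bigl(\frac{x_1^2}{x_2}\frac{dA}{d\sigma}\Bigr)
 -(x_1f_{12}+x_2U)A=x_1x_2(c_{13}-c_{23})Y>0 .
\]
Here $x_1f_{12}+x_2U=2x_1(U_1+U_2)+(x_2-x_1)U$ is bounded, as
$U=O(\sigma^{-2})$. Clearly $A\not\equiv0$. If $C\sigma^n$, $n\geqslant1$, is
its leading term, then the leading term on the left is a positive multiple of
$C\sigma^{n-1}$. Hence $C>0$, and $X,W_1>0$ for small $\sigma>0$.

The difference $x_3-x_2$ starts positive and is decreasing, since
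$f_3-f_2=2/u_2-2/u_3<0$. While $x_2\leqslant x_3$, the first two lines of
\eqref{eq:W} show that $X/x_1$, $Y/x_2$, $W_1$ and $W_2$ increase, and so
stay positive. On this range $W_3>0$ too, because $f_2>0$ and
\[
 x_2W_3-x_3W_2=\bigl((x_3-x_2)f_2+x_2(f_2-f_3)\bigr)Y>0 .
\]
Once $x_3\leqslant x_2$, the first and third lines show that $X/x_1$,
$Y/x_3$, $W_1$ and $W_3$ stay positive. In view of \eqref{eq:XY}, we have
proved:

\begin{proposition}\label{prop:monotone}
Suppose that \eqref{eq:bal} and \eqref{eq:c} hold for $-\alpha<s<S$. Then, at
each fixed $s$ in this range, $\partial_\beta a_1$ and
$\partial_\beta\lambda_1$ are positive, while $\partial_\beta a_3$ and
$\partial_\beta\lambda_3$ are negative.\qed
\end{proposition}

Suppose now that $\beta_0<\beta_1$ both give balanced solutions. Let $S$ be
the supremum of the $s_1$ such that every solution with
$\beta\in[\beta_0,\beta_1]$ exists and satisfies \eqref{eq:bal} and
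\eqref{eq:c} on $(-\alpha,s_1]$. By \eqref{eq:taylor}, $S>-\alpha$. On
$(-\alpha,S)$, Proposition~\ref{prop:monotone} traps $a_1$, $a_3$,
$\lambda_1$ and $\lambda_3$ between their values for $\beta_0$ and $\beta_1$.
It also shows that $w$ decreases with $\beta$ and that
$\mu=(\lambda_1-\lambda_3)/(\lambda_1+\lambda_3)$ increases with $\beta$.

Assume that $S$ is finite. The $u_k$ are bounded away from zero near $S$, so
by \eqref{eq:ssys} all these solutions extend beyond $S$. At $s=S$ they
satisfy
\[
 w\geqslant w_{\beta_1}>0,\qquad\mu\geqslant\mu_{\beta_0}>0,\qquad
 \mu/w\leqslant\mu_{\beta_1}/w_{\beta_1}.
\]
So \eqref{eq:bal} and \eqref{eq:barrier}, and hence \eqref{eq:c}, hold at
$S$. By compactness of $[\beta_0,\beta_1]$, conditions \eqref{eq:bal} and
\eqref{eq:c} hold a little further, contrary to the definition of~$S$.

Thus $S=\infty$. As $dw/ds=\lambda_3-\lambda_1$ decreases with $\beta$, the
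difference $w_{\beta_0}-w_{\beta_1}$ is a positive increasing function of
$s$. This contradicts~\eqref{eq:wzero}.

There is therefore a unique balanced value $\beta(\alpha)$. By
Proposition~\ref{prop:exist}, types I and II occur exactly for
$\beta>\beta(\alpha)$ and $\beta<\beta(\alpha)$. Both regions are open, so
$\beta(\alpha)$ is continuous.

\begin{theorem}\label{thm:unique}
For each $\alpha\in(0,1)$ there is exactly one $\beta=\beta(\alpha)$ for
which the solution with data \eqref{eq:data} is complete. The resulting
metrics $g_\alpha$ on $M_{1,1}$ depend continuously on~$\alpha$.\qed
\end{theorem}

\section{Solutions: Asymptotics and Classification}

Consider $g_\alpha$, and put $y=s/v$ and $\chi=sv_s/v$. Then $0<y<1/2$ for
$s>0$, and $s(\log y)_s=1-\chi$. We have
$\lambda_{1},\lambda_3=\frac12v_s(1\pm\mu)$ and $f_1,f_3=2v/N\pm2w/R$, so
\eqref{eq:ssys} gives
\[
 s(\log\chi)_s=1-\chi+\frac{2s(s+1)}R-\frac{2s(s-1)}N
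 -\chi\Bigl(\frac{(1+\mu^2)v^2}N+\frac{2\mu wv}R\Bigr).
\]
The right-hand side is at most $3-2\chi+o(1)$. So $\chi$ is bounded at
infinity and $v=O(s^2)$. Since $\mu=O(1/s)$ by \eqref{eq:barrier}, we obtain
\begin{equation}\label{eq:chi}
 s(\log\chi)_s=3-\chi-\frac{\chi+2y^2}{1-y^2}+O(1/s).
\end{equation}

If $y\to1/2$, then all ratios $a_i/a_j$ tend to $1$ and \eqref{eq:small}
holds for $k=3$. This is impossible, as $\Phi_3>0$. So there is a $y_0<1/2$
such that $y\leqslant y_0$ for arbitrarily large $s$. At $\chi=1$ the main
term of \eqref{eq:chi} is $(1-4y^2)/(1-y^2)$. Hence there is a $\delta>0$
such that $s(\log\chi)_s\geqslant\delta$ whenever $s$ is large,
$y\leqslant y_0$ and $\chi\leqslant1+\delta$.

In particular, for large $s$ the function $y$ has no local minimum of value
at most $y_0$. It follows that eventually $y\leqslant y_0$, and then that
eventually $\chi\geqslant1+\delta$. So $y=O(s^{-\delta})$, and \eqref{eq:chi}
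becomes $s(\log\chi)_s=3-2\chi+O(y^2+1/s)$. This shows that $\chi-3/2$ decays
like a negative power of $s$, so $v/s^{3/2}$ has a positive limit $C$. Then
$y^2=O(1/s)$, and the same equation gives
\[
 \chi=\tfrac32+O(1/s),\qquad v=Cs^{3/2}\bigl(1+O(1/s)\bigr).
\]

The constraint in \eqref{eq:ode} is now
$\dot s^3=\frac89s^3v^{-1}(1+O(1/s))$. Integrating, we find an $\ell>0$ such
that, up to factors $1+O(1/t)$,
\[
 a_1,a_3\sim t^3/18,\quad a_2\sim\ell t^2/6,\quad
 \dot a_1,\dot a_3\sim t^2/6,\quad\dot a_2\sim\ell t/3 .
\]
As $p+q=0$, the vectors $E_k\pm\tE_k$ are orthogonal, with squared lengths
$R_k/x_k$ and $N_k/x_k$. Hence $|g_\alpha-g_\infty|_{g_\infty}=O(1/t)$, where
\begin{multline}\label{eq:ALC}
 g_\infty=dt^2+\tfrac16t^2(e_1^2+\te_1^2+e_3^2+\te_3^2)\\
 +\tfrac19t^2(e_2-\te_2)^2+\tfrac14\ell^2(e_2+\te_2)^2 .
\end{multline}
On $(0,\infty)\times G$ this is a circle bundle with fibres of constant
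length over the Calabi--Yau cone on $T^{1,1}$. The generator
$\exp\pi(E_3-\tE_3)$ of the principal isotropy group changes the sign of
$e_2+\te_2$. So the circle bundle on the end of $M_{1,1}$ is not orientable,
which is the meaning of \emph{dihedral type}.

The manifold $M_{1,1}$ is simply connected. If the holonomy of $g_\alpha$
were smaller than $\G$, there would be a parallel vector
field~\cite{Bryant} and a $G$-invariant splitting $\R^k\times M'$ with
$k\geqslant1$. The group $G$ fixes a point of $\R^k$ and has cohomogeneity
one, so it would be transitive on $M'$. Then $M'$ would be compact, flat and
simply connected, hence a point. But $M_{1,1}$ is not contractible.

Since $g_\alpha$ is not flat, it is not homogeneous. Its connected isometry
group therefore has the same orbits as $G$ and is compact. If its Lie algebra
were larger than $\mathfrak g$, it would be $2\su(2)+\un(1)$ or $3\su(2)$ by
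\S\ref{sec:orbits}. In both cases $\mathfrak g$ is an ideal, because any
other copy of $2\su(2)$ in $3\su(2)$ contains a conjugate of the diagonal and
is not transitive. There would thus be a non-zero left-invariant vector field
preserving $\omega=\sum\dot a_i\,e_i\wedge\te_i$. Its two components in
$\mathfrak{so}(3)$ would commute with the diagonal matrix with entries
$\dot a_i^2$. This is impossible, as $\dot a_1>\dot a_3>\dot a_2$ for
large~$t$.

A homothety between two of the $g_\alpha$ therefore induces an automorphism
of $\mathfrak g$ and preserves the singular orbit. By \eqref{eq:metric}, the
metric at $t=0$ has two eigenvalues on $\mathfrak m_1+\mathfrak m_2$ relative
to the Killing form, and their ratio is $(1+\alpha)/(1-\alpha)$. So $\alpha$
is a homothety invariant.

\begin{theorem}\label{thm:A7}
The complete metrics $g_\alpha$, $0<\alpha<1$, have holonomy $\G$ and are
pairwise non-homothetic. Their Killing algebra is $2\su(2)$. They are ALC of
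dihedral type, with asymptotic model~\eqref{eq:ALC}.\qed
\end{theorem}

We can now assemble the classification. For $G$ simple, a complete metric
with holonomy $\G$ is homothetic to one in the first block of
Table~\ref{tab:all}, by~\cite{CS}. Otherwise, Theorem~\ref{thm:orbits} lets
us pass to the universal cover and apply Proposition~\ref{prop:bc}.

For the first alternative of that proposition we quote
\cite[Theorem~E]{FHN1}: a complete simply-connected
$\SU(2)^2\times\Un(1)$-invariant $\G$-manifold of this form is homothetic to
one in the second block of the table. Here $m$ and $n$ are coprime positive
integers, and $M_{m,n}$ is the circle bundle over the canonical bundle of
$\C P^1\times\C P^1$ with first Chern class $(m,-n)$.

In the second alternative, Theorem~\ref{thm:unique} shows that the metric is
locally isometric to some $g_\alpha$, up to scale. Both metrics are complete
and analytic on simply-connected manifolds, so they are isometric.

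\begin{theorem}\label{thm:main}
Let $M$ be a complete Riemannian manifold with holonomy $\G$ on which a
compact Lie group acts isometrically with cohomogeneity one. Then $\pi_1(M)$
is finite and the universal cover of $M$ is homothetic to one of the metrics
in Table~\ref{tab:all}. All of these occur. Those with Killing algebra
$2\su(2)$ are exactly the metrics $g_\alpha$, $0<\alpha<1$.\qed
\end{theorem}

In particular, the $\SU(2)^2$-invariant dihedral metrics constructed
in~\cite{FHN2} are among the $g_\alpha$.

\begin{table}[tp]
\small
\begin{tabular}{@{}lllll@{}}
\toprule
$M$&Symmetry&End&Up to scale&Source\\
\midrule
$\Lambda^2_-S^4$&$\SP(2)$&AC&one metric&\cite{BS}\\
$\Lambda^2_-\C P^2$&$\SU(3)$&AC&one metric&\cite{BS}\\
\midrule
$S^3\times\R^4$&$\SU(2)^3$&AC&one metric&\cite{BS}\\
$S^3\times\R^4$&$\SU(2)^2\times\Un(1)$&ALC&family $\mathbb B_7$&\cite{BGGG,Bog}\\
$S^3\times\R^4$&$\SU(2)^2\times\Un(1)$&ALC&family $\mathbb D_7$&\cite{FHN1}\\
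$M_{m,n}$&$\SU(2)^2\times\Un(1)$&AC&one metric&\cite{FHN1}\\
$M_{m,n}$&$\SU(2)^2\times\Un(1)$&ALC&one family&\cite{FHN1}\\
\midrule
$M_{1,1}$&$\SU(2)^2$&dihedral ALC&family $\mathbb A_7$&Theorem~\ref{thm:A7}\\
\bottomrule
\end{tabular}
\medskip
\caption{Complete simply-connected cohomogeneity-one manifolds with holonomy
$\G$. Each family has one parameter, and AC means asymptotically conical.}
\label{tab:all}
\end{table}

\section{Smoothness at the Singular Orbit}\label{sec:smooth}

It remains to prove the local statements used in \S\ref{sec:bc}. We return to
the notation $v=a_1+a_2$, $w=a_1-a_2$. For a smooth solution with the data
\eqref{eq:data} we may write $\zeta=vZ$ and $a_3=1+v^2B$, with $Z$ and $B$
smooth. Then
\[
 N_3=v^2(1-v^2B^2),\quad R_3=(2+v^2B)^2-w^2,\quad
 f_3=\frac{2(2+v^2B)}{R_3}-\frac{2B}{1-v^2B^2}.
\]
With $D=\sqrt{R_3(1-v^2B^2)(1-v^2Z^2)}$, the system \eqref{eq:vsys} becomes
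\begin{gather*}
 vw_v=v^2Z,\qquad v\kappa_v=-\tfrac32v^2\kappa^2Df_3,\qquad
 vB_v=-2B+\kappa D,\\
 vZ_v=-Z+(1-v^2Z^2)\Bigl(\frac w{R_3}-\frac Z{1-v^2B^2}\Bigr).
\end{gather*}
The right-hand sides are analytic in $(v^2,w,\kappa,B,Z)$. They vanish at
$v=0$ exactly when $2B=\kappa\sqrt{4-w^2}$ and $2Z=w/(4-w^2)$. At such a
point their linearisation in $(w,\kappa,B,Z)$ is triangular, with eigenvalues
$0,0,-2,-2$.

None of these is a positive integer. By the classical Briot--Bouquet theorem
there is therefore a unique formal power series solution for each
$w(0)\in(-2,2)$ and $\kappa(0)\in\R$. It converges and depends analytically
on these initial values. By uniqueness it is even in $v$, which
gives~\eqref{eq:taylor}. Any other smooth solution with the same initial
values differs from it by a function $\Delta$ that vanishes to infinite order
and satisfies $v|\Delta_v|\leqslant C|\Delta|$. Hence $\Delta=0$.

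Now let $\kappa(0)>0$, and identify $v$ with the modulus of the coordinate
$\upsilon$ on the fibre $\C$ of $M_{1,1}$. Put $z=e_1+ie_2$ and
$\tilde z=\te_1+i\te_2$. The form \eqref{eq:phi} is
$\phi=(\te_{12}-e_{12})\wedge(e_3+\te_3)+d\Theta$, where
\[
 2\Theta=w\re(z\wedge\tilde z)+v\re(z\wedge\bar{\tilde z})
 +Bv^2(e_3-\te_3)\wedge(e_3+\te_3).
\]
The forms $e_{12}$, $\te_{12}$, $e_3+\te_3$ and $z\wedge\tilde z$ descend to
$G/H$. The circle $H$ acts on $z\wedge\bar{\tilde z}$ with weight $\pm2$, so
$v\,z\wedge\bar{\tilde z}$ extends smoothly on replacing $v$ by $\upsilon$ or
$\bar\upsilon$. The form $v^2(e_3-\te_3)$ is a constant multiple of
$\im(\bar\upsilon\,\nabla\upsilon)$, where $\nabla$ is defined by the
$H$-connection $\frac12(e_3-\te_3)$. Finally, $w$ and $B$ are smooth
functions of $|\upsilon|^2$. Thus $\phi$ is smooth across the zero section.

Off the zero section $\phi$ is positive, with volume form
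\[
 \frac{\sqrt F}{2\dot v}\,dv\wedge e_1\wedge\te_1\wedge e_2\wedge\te_2
 \wedge e_3\wedge\te_3 .
\]
Both $\sqrt F/v$ and $\dot v$ have positive limits at $v=0$, and
$v\,dv\wedge(e_3-\te_3)$ is a multiple of the area form of the fibre. So this
volume form has a non-zero limit on the zero section. The bilinear form
$(X\hook\phi)\wedge(Y\hook\phi)\wedge\phi$ is therefore non-degenerate there,
and it is definite by continuity. Hence $\phi$ is a smooth $\G$-structure
near the zero section, and it is torsion-free by continuity.

\end{document}
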